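# Stability of the unitary Fermi gas and condensation of fermion pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the many-body Hamiltonian of spin-½ fermions in three dimensions with a zero-range interaction of scattering length $\mathfrak a$. We prove that it is stable for all particle numbers, with the optimal constant, and that it obeys a Lieb–Thirring inequality at unitarity. For $\mathfrak a>0$ we derive Gross–Pitaevskii theory and complete condensation of pairs in a domain, with no BCS approximation. We also find the low-density equation of state. The coupling is given by the four-body dimer–dimer scattering length, which is positive and strictly smaller than its BCS value.

## 1. Introduction and results

### Previous results

Frank, Lemm and Simon [FLS] showed that tightly bound fermion pairs in a domain are described by Gross–Pitaevskii (GP) theory with Dirichlet boundary conditions. Like [HS, HSc, BHS], they restrict attention to quasi-free (BCS) states. The underlying question is whether the true ground state is a condensate of pairs, and with which coupling.

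For zero-range interactions, BCS theory gives a dimer–dimer scattering length $2\mathfrak a$. A numerical solution of the four-body problem gives about $0.6\,\mathfrak a$ [PSS]. For elementary bosons, the many-body theorems are due to Dyson, Lieb, Seiringer and Yngvason [D, LY, LSY, LS]. To my knowledge there is no such theorem for bound fermion pairs.

The first obstacle is stability. The zero-range model is given by the Skornyakov–Ter-Martirosyan (STM) quadratic form [DFT, FT]. It was known to be bounded below for $N+1$ particles ([MS1], following [CDFMT]) and for $2+2$ particles [MS2]. The general case is posed as an open problem in [MS1, MS2]. The Lieb–Thirring inequality of [FS] concerns a different point-interaction model.

### The model

Let $\mathcal F$ be the Fock space of fermions on $\mathbb R^3$ with spin $\sigma=\pm$. Its sectors are $\mathcal F_{N_+,N_-}$, and $\mathcal N$ is the number operator. We write $f_x=f(\cdot-x)$, $T_x$ for translation on $\mathcal F$, and $\Psi\Psi'$ for the exterior product. The densities are $\rho_\sigma(x)=\|a_\sigma(x)\Psi\|^2$. A *field* is an element of $\mathcal K=L^2(\mathbb R^3;\mathcal F)$.

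For $\kappa\ge0$ set
$$h=-\Delta+\kappa^2,\quad p_t=e^{-th}\delta,\quad P_{t,x}=a_-(p_{t,x})a_+(p_{t,x}),\quad m_\kappa(t)=\int_t^\infty\|p_s\|_2^2\,ds ,$$
where $\|p_s\|_2^2=(8\pi s)^{-3/2}e^{-2\kappa^2s}$. Given $1/\mathfrak a\in\mathbb R$, fix $\kappa\ge\max(0,1/\mathfrak a)$. The Hamiltonian with ultraviolet cutoff $t$ is
$$H_t=d\Gamma(he^{-2th}-\kappa^2)-\lambda_t\int P_{t,x}^*P_{t,x}\,dx,\qquad \lambda_t^{-1}=m_\kappa(t)+\frac{\kappa-1/\mathfrak a}{8\pi}.$$
This is the usual renormalization, $\lambda_t^{-1}=\int\frac{e^{-2tk^2}}{2k^2}\frac{dk}{(2\pi)^3}-\frac1{8\pi\mathfrak a}+o(1)$.

### New results

**Theorem 1 (stability).** The following hold on every sector $\mathcal F_{N_+,N_-}$.

1. As $t\downarrow0$, $H_t$ converges in the strong resolvent sense to a semibounded self-adjoint operator $H_{\mathfrak a}$, independent of $\kappa$. Its form $q_{\mathfrak a}$ extends the STM form.
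2. If $\mathfrak a>0$, then $H_{\mathfrak a}\ge-(N_++N_-)/\mathfrak a^2$. For $N_+=N_-$ this is the bottom of the spectrum.
3. If $1/\mathfrak a\le0$ and $\|\Psi\|=1$, then $q_{\mathfrak a}(\Psi)\ge\frac16\sum_\sigma\int\rho_\sigma^{5/3}$.

By part 3, the Bertsch parameter (the ratio of the unitary to the free ground state energy density) exceeds $0.018$.

For $\mathfrak a=1$ the dimer has energy $-2$ and wave function
$$\phi(x)=\frac{e^{-|x|}}{\sqrt{2\pi}\,|x|}=c_0\int_0^\infty p_{2t}(x)\,dt,\qquad c_0=\sqrt{32\pi}\quad(\kappa=1).$$
The dimer–dimer scattering length is $\mathfrak a_{dd}=g\mathfrak a/2\pi$, where $g$ is the four-body scattering energy defined in (9).

Let $E(N,\mathfrak a,\Omega,W)$ be the infimum of $q_{\mathfrak a}(\Psi)+\int W(\rho_++\rho_-)$ over normalized $\Psi\in\mathcal F_{N,N}$ with all particles in $\overline\Omega$. The pair density matrix is defined by
$$\langle\Phi,\gamma^{(2)}\Phi\rangle=\Big\|\iint\overline{\Phi(x,y)}\,a_-(y)a_+(x)\Psi\,dx\,dy\Big\|^2 .$$
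The Cauchy–Schwarz inequality gives Yang's bound $\gamma^{(2)}\le N$ [Y].

**Theorem 2 (pair condensation).** Let $\Omega$ be a bounded connected Lipschitz domain and let $W\in L^\infty(\Omega)$ be real. If $N\to\infty$ and $N\mathfrak a\to\alpha\in(0,\infty)$, then
$$\frac{E(N,\mathfrak a,\Omega,W)}N+\frac2{\mathfrak a^2}\ \to\ e_{GP}:=\min_{v\in H^1_0(\Omega),\ \|v\|_2=1}\int\Big(\tfrac12|\nabla v|^2+2W|v|^2+g\alpha|v|^4\Big).$$
Let $v_*\ge0$ be the minimizer. For all normalized states in $\overline\Omega$ with energy $E+o(N)$, we have $\rho_\sigma/N\to v_*^2$ in $L^1$ and
$$\frac1N\langle\Phi,\gamma^{(2)}\Phi\rangle\to1,\qquad \Phi(x,y)=\mathfrak a^{-3/2}\,v_*\Big(\frac{x+y}2\Big)\,\phi\Big(\frac{x-y}{\mathfrak a}\Big).$$

**Theorem 3 (equation of state).** We have $0<\mathfrak a_{dd}<2\mathfrak a$ for $\mathfrak a>0$. If $N\mathfrak a/L\to\infty$ and $N\mathfrak a^3/L^3\to0$, then
$$E(N,\mathfrak a,(0,L)^3,0)=-\frac{2N}{\mathfrak a^2}+2\pi\mathfrak a_{dd}\frac{N^2}{L^3}\,(1+o(1)).$$

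Theorem 3 covers the thermodynamic limit followed by the low-density limit. It shows that the BCS coupling is wrong at leading order.

Condensation is proved only in the GP limit. Its thermodynamic version, recently announced for hard-sphere bosons [O], is not treated here. We also do not decide whether the STM domain is a core for $q_{\mathfrak a}$. The lower bounds of Theorem 1 hold for the STM form in either case.

## 2. A monotonicity formula

For $\Psi\in\mathcal F_{N_+,N_-}$ and a field $c$ with values in $\mathcal F_{N_+-1,N_--1}$, define
$$F^\kappa_t(\Psi,c)=\langle\Psi,d\Gamma(he^{-2th})\Psi\rangle-2\operatorname{Re}\int\langle c(x),P_{t,x}\Psi\rangle\,dx+m_\kappa(t)\|c\|^2,$$
$$Q_\sigma(t,x)=2a_\sigma(hp_{t,x})\Psi-\sigma a^*_{-\sigma}(p_{t,x})c(x),\qquad R_\sigma(t,x)=a_\sigma(p_{t,x})c(x).$$
Everything below rests on the following identity. It was suggested by Lieb's spin reflection positivity [L]. For completions of squares in repulsive Fermi gases, see [GHNS].

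**Lemma 4.**
$$F_t^\kappa(\Psi,c)=\frac12\sum_\sigma\int_t^\infty ds\int dx\,\big(\|Q_\sigma(s,x)\|^2+\|R_\sigma(s,x)\|^2\big).\tag{1}$$

*Proof.* Write $p=p_{t,x}$. Since $-\partial_tP_{t,x}=\sum_\sigma\sigma a_{-\sigma}(p)a_\sigma(hp)$,
$$-\partial_tF_t^\kappa=\sum_\sigma\int\Big(2\|a_\sigma(hp)\Psi\|^2-2\sigma\operatorname{Re}\langle a^*_{-\sigma}(p)c(x),a_\sigma(hp)\Psi\rangle+\tfrac12\|p\|^2\|c(x)\|^2\Big)dx.$$
The anticommutation relations give
$$\|p\|^2\|c(x)\|^2=\|a^*_{-\sigma}(p)c(x)\|^2+\|a_{-\sigma}(p)c(x)\|^2,\tag{2}$$
which completes the square. Finally, $F^\kappa_t\to0$ as $t\to\infty$. ∎

Put $\mathcal A(\Psi,c)=2^{-1/2}(Q_+,Q_-,R_+,R_-)$ and
$$\mathcal E^\kappa(\Psi,c)=\lim_{t\downarrow0}F_t^\kappa(\Psi,c)=\|\mathcal A(\Psi,c)\|^2_{L^2(dt\,dx)}\in[0,\infty].$$

### Convergence and the lower bound

Directly from the definitions,
$$e^{2\kappa^2t}F_t^\kappa=F^0_t+\kappa^2\langle\Psi,d\Gamma(e^{2t\Delta})\Psi\rangle+\|c\|^2\int_0^\infty\frac{e^{-2\kappa^2s}-1}{(8\pi(s+t))^{3/2}}\,ds.$$
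Hence
$$\mathcal E^\kappa=\mathcal E^0+\kappa^2\langle\Psi,\mathcal N\Psi\rangle-\frac\kappa{8\pi}\|c\|^2.\tag{3}$$

Let $\mathcal D$ be the set of $\Psi$ for which $\mathcal E^0(\Psi,c)<\infty$ for some $c$. It contains $H^1$, with $c=0$. Since $\min_cF_t^\kappa\ge0$, we have $F^\kappa_t\ge m_\kappa(t)\|c-P_{t,\cdot}\Psi/m_\kappa(t)\|^2$. The *charge* $c$ is therefore unique:
$$c=\lim_{t\downarrow0}P_{t,\cdot}\Psi/m_\kappa(t).\tag{4}$$
Define $q_{\mathfrak a}=\mathcal E^0-\|c\|^2/(8\pi\mathfrak a)$ on $\mathcal D$.

Let $\nu=(\kappa-1/\mathfrak a)/8\pi\ge0$. The form of $H_t+\kappa^2\mathcal N$ is $\min_c(F^\kappa_t+\nu\|c\|^2)$. By (1) it is nonnegative and increases as $t\downarrow0$. By (3) its limit is at most $q_{\mathfrak a}+\kappa^2\mathcal N$.

Conversely, suppose the limit at $\Psi$ is $S<\infty$. The minimizers $c_t$ satisfy $F_s^\kappa(\Psi,c_t)+\nu\|c_t\|^2\le S$ for $t\le s$. Taking $s=1$ shows that they are bounded. Any weak limit point $c$ satisfies the same inequality for all $s>0$. So the limit form equals $q_{\mathfrak a}+\kappa^2\mathcal N$.

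An increasing family of closed nonnegative forms with a densely defined limit has a closed limit, and the operators converge in the strong resolvent sense [S]. This proves the convergence in part 1. Taking $\kappa=1/\mathfrak a$ proves the inequality in part 2.

### Agreement with the STM form

Let $H_0=d\Gamma(-\Delta)$ and $\mu>0$. In momentum space, $\int a_+^*(x)a_-^*(x)c(x)dx$ is the function $\sum_{i,l}j_{il}$, where
$$j_{il}=\pm(2\pi)^{-3/2}(N_+N_-)^{-1/2}\,\hat c(k_i+k_l';Z)$$
and $Z$ lists the other momenta. The STM form is defined on $\Psi=\varphi+(H_0+\mu)^{-1}\sum j_{il}$, with $\varphi\in H^1$ and $c\in H^{1/2}$. With $\epsilon=P^2/2+|Z|^2+\mu$, it equals
$$\langle\varphi,(H_0+\mu)\varphi\rangle-\mu\|\Psi\|^2+\frac1{8\pi}\int\Big(\sqrt{\epsilon/2}-\frac1{\mathfrak a}\Big)|\hat c(P;Z)|^2-\sum_{(i,l)\ne(i',l')}\int\frac{\overline{j_{il}}\,j_{i'l'}}{H_0+\mu}.\tag{5}$$

It suffices to treat $1/\mathfrak a=0$. First let $\hat\varphi$ and $\hat c$ be bounded with compact support, and expand $F^0_t+\mu\|\Psi\|^2$. The terms containing $\varphi$, or two different $j$'s, have compactly supported integrands. They converge to the first and last terms of (5).

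The remaining terms give the integral of $|\hat c(P;Z)|^2$ against
$$\int\Big(\frac{K_t+\mu}{(2k^2+\epsilon)^2}-\frac{2e^{-t(2k^2+P^2/2)}}{2k^2+\epsilon}+\frac{e^{-2tk^2}}{2k^2}\Big)\frac{dk}{(2\pi)^3}.$$
Here $K_t$ is the symbol of $d\Gamma(-\Delta e^{2t\Delta})$ at $(P/2+k,P/2-k,Z)$. By Taylor's formula, $K_t=2k^2e^{-2tk^2}+O(1)$ uniformly in $t$. The integrand is therefore uniformly $O(|k|^{-4})$ at infinity, and the integral tends to $\sqrt{\epsilon/2}/8\pi$.

The form (5) is continuous on $H^1\times H^{1/2}$ [FT]. This is the Schur test for the kernel $|k|^{-1/2}(k^2+k'^2)^{-1}|k'|^{-1/2}$. Since $q_\infty$ is closed, the equality extends to the whole STM domain.

### The Lieb–Thirring inequality

We argue pointwise in $x$, in the spirit of Rumin [R]. Take $\kappa=0$ and put
$$e(x)=\tfrac12\int_0^\infty\big(\|Q_\sigma\|^2+\|R_{-\sigma}\|^2\big)dt,\qquad f(t)=2\|a_\sigma(hp_{t,x})\Psi\|.$$
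For almost every $x$ we have three facts.

- $2\rho_\sigma(x)^{1/2}\le\int f$, by integrating $\partial_ta_\sigma(p_{t,x})\Psi$.
- $f(t)\le2\|hp_t\|=C_*t^{-7/4}$, where $C_*^2=\frac{15}4(8\pi)^{-3/2}$.
- $\int(f(t)-\|c(x)\|\,\|p_t\|)^2dt\le2e(x)$, by (2) and the triangle inequality.

Let $w=1$ on $(0,T)$ and $w=-2(t/T)^{-3/4}$ on $(T,\infty)$. Then $\int w\|p_t\|\,dt=0$ and $\int w^2=9T$. Therefore
$$2\rho_\sigma^{1/2}\le\int wf+\int(1-w)f\le3\sqrt{2Te}+\tfrac83C_*T^{-3/4}.$$
The infimum over $T$ is $5(2e)^{3/10}(4C_*/3)^{2/5}$. Thus
$$e\ge4\pi(2/5)^{10/3}(3/20)^{2/3}\rho_\sigma^{5/3}\ge\tfrac16\rho_\sigma^{5/3}.$$
Integrating over $x$ and summing over $\sigma$ proves part 3.

### Separated dimers

**From now on we scale so that $\mathfrak a=\kappa=1$, and write $\mathcal E=\mathcal E^1=q_1+\mathcal N$.** Note that $\|p_t\|_1=e^{-t}$ and $2h\phi=c_0\delta$.

Let $v\in C_c^\infty$ be real with $\|v\|_2=1$, and put $v_L=L^{-3/2}v(\cdot/L)$. The pair state $v_L(\frac{x+y}2)\phi(x-y)$ has charge $c_0v_L$ and $\mathcal E=\frac12\|\nabla v_L\|^2$. Indeed, with $\mu=2$ and $s^2=1+P^2/4$, formula (5) gives the multiplier $c_0^2\big[\frac{(s-1)^2}{16\pi}+\frac{s-1}{8\pi}\big]=P^2/2$.

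Multiply this state by $\vartheta((x-y)/L)$, where $\vartheta\in C_c^\infty$ is radial, has small support and equals $1$ near $0$. The change is exponentially small in $H^1$. After normalizing, we obtain a compactly supported state $D$ with
$$c^D=(1+O(e^{-\delta L}))\,c_0v_L,\qquad\mathcal E(D)=\tfrac12L^{-2}\|\nabla v\|^2+O(e^{-\delta L}).\tag{6}$$

**Lemma 5.** Let $\Psi_1,\Psi_2\in\mathcal D$ be normalized, with even particle numbers. If they live in closed sets whose intersection has measure zero, then $\mathcal E(\Psi_1\Psi_2)=\mathcal E(\Psi_1)+\mathcal E(\Psi_2)$.

*Proof.* By (4), $c_i(x)$ lives in the $i$th set and vanishes for $x$ outside it. Take $c=c_1\Psi_2+\Psi_1c_2$. All cross terms in $F_t(\Psi_1\Psi_2,c)$ vanish, by counting the particles in each set. So $F_t$ is additive. ∎

Placing $N$ copies of $D$ far apart and letting $L\to\infty$ shows that part 2 is sharp. Theorem 1 is proved.

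## 3. The structure of low-energy states

Let $\Psi\in\mathcal D$ and $u=c/c_0$. Write $\Xi(x)\approx\Xi'(x)$ if the difference has $L^2(dx)$ norm at most $C\,\mathcal E(\Psi)^{1/2}$, with $C$ independent of $\Psi$ and of the particle numbers. Write $\approx_z$ if the constant is $C(1+|z|)$. These relations are preserved by translations and by uniformly bounded operators such as $a_\sigma(f_x)$ and $a_\sigma^*(f_x)$.

Fix nonnegative $j,f^0\in C_c^\infty(\{|x|<\frac12\})$ with $\int j=1$ and $\langle f^0,\phi*f^0\rangle=1$. Define the bounded, local pair operator
$$b_x=\int j(z)\,a_-(f^0_{x+z})a_+(f^0_{x+z})\,dz.$$
Call a particle *$r$-crowded* if another particle of the same spin lies within distance $r$.

**Lemma 6.**

(a) $u(x+z)\approx_zu(x)$.

(b) $a_\sigma(x)\Psi\approx\sigma a^*_{-\sigma}(\phi_x)u(x)$ and $a_\sigma(\phi_x)u(x)\approx0$.

(c) $b_x\Psi\approx u(x)\approx a_-(\phi_x)a_+(x)\Psi$ and $\rho_\sigma(x)^{1/2}\approx\|b_x\Psi\|$. Also $\nabla_xb_x\Psi\approx0$ and $a_\sigma(x+z)b_x\Psi\approx_z0$.

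(d) For $r\ge1$, the expected number of $r$-crowded particles is at most $Cr^3\mathcal E(\Psi)$.

*Proof.* (a) The functions $f=\int w(t)p_t\,dt$, with $w\in C_c^\infty(0,\infty)$ real, form a space invariant under $h$. Integrating $Q_\sigma$ and $R_\sigma$ against $w$ gives
$$2a_\sigma(hf_x)\Psi\approx\sigma a^*_{-\sigma}(f_x)c(x),\qquad a_\sigma(f_x)c(x)\approx0.\tag{7}$$
Fix such an $f$ with $\|f\|=1$, and put $A_x=a_\sigma(f_x)a_\sigma(hf_x)$. Applying $a_\pm(f_x)$ to the first relation and using the second, we get
$$A_x\Psi\approx0,\qquad c(x)\approx2a_-(f_x)a_+(hf_x)\Psi .$$

Let $y=x+z$ and $f'\in\{f,hf\}$. Since $A_x$ commutes with all annihilators, $A_xc(y)\approx0$. For the same reason, (7) gives $A_xa_\sigma^*(f'_y)c(y)\approx0$. Taking the commutator of $A_x$ and $a_\sigma^*(f'_y)$,
$$\big(\langle hf,f'_z\rangle\,a_\sigma(f_x)-\langle f,f'_z\rangle\,a_\sigma(hf_x)\big)c(y)\approx0.$$
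At $z=0$, the matrix of these two equations is, up to signs and order, the Gram matrix of $f$ and $hf$. It is therefore uniformly invertible for small $z$. Hence $a_\sigma(hf_x)c(y)\approx0$ for small $z$.

Now apply (7) to either factor of $2a_-(hf_x)a_+(hf_y)\Psi$. This gives
$$\langle hf,f_z\rangle\,c(y)\approx2a_-(hf_x)a_+(hf_y)\Psi\approx\langle hf,f_z\rangle\,c(x).$$
Since $\langle hf,f\rangle\ge1$, this proves (a) for small $z$. The triangle inequality extends it to all $z$.

(b) The map $\Xi\mapsto\iint p_t(z)\,\Xi(t,x+z)\,dz\,dt$ is bounded from $L^2(dt\,dx)$ to $L^2(dx)$. Apply it to $Q_\sigma$ and $R_\sigma$. By (a), we may replace $c(x+z)$ by $c(x)$, because
$$\iint\|p_t\|_2\,p_t(z)(1+|z|)\,dz\,dt<\infty .$$
Then use $\int2he^{-2th}dt=1$ and $c_0\int p_{2t}\,dt=\phi$.

(c) Since $f^0=(2/c_0)\,\phi*hf^0$, parts (a) and (b) give $a_\sigma(f^0_x)u(x)\approx0$. Hence
$$a_-(f^0_x)a_+(f^0_x)\Psi\approx a_-(f_x^0)\,a_-^*((\phi*f^0)_x)\,u(x)\approx u(x).$$
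Convolving with $j$ and with $\nabla j$ gives $b_x\Psi\approx u(x)$ and $\nabla b_x\Psi\approx0$. Next,
$$b_xa_\sigma(x+z)\Psi\approx_z\sigma\,b_xa^*_{-\sigma}(\phi_{x+z})u(x)\approx0,$$
because the spin-$\sigma$ annihilator in $b_x$ can be moved onto $u(x)$. The other two claims follow from (b) and the anticommutation relations.

(d) Let $I_r(x)$ be the indicator that a spin-$\sigma$ particle lies within $r$ of $x$. We must bound $\int\|I_r(x)a_\sigma(x)\Psi\|^2dx$. Since $I_r(x)$ commutes with $a^*_{-\sigma}$, it suffices to bound $\int\|I_r(x)b_x\Psi\|^2dx$. By (c),
$$\int\|I_1(x)b_x\Psi\|^2dx\le\int_{|z|<1}\int\|a_\sigma(x+z)b_x\Psi\|^2dx\,dz\le C\mathcal E.\tag{8}$$

Fix a configuration $Z$ and put $w(x)=(b_x\Psi)(Z)$. Tile space by cubes $B$ of side $r$. If $B$ meets $\{I_r=1\}$, then the concentric cube $5B$ contains a unit ball on which $I_1=1$. The Sobolev inequality $\|w-\bar w\|_{L^6(5B)}\le C\|\nabla w\|_{L^2(5B)}$, with $\bar w$ the mean, then gives
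$$\int_B|w|^2\le Cr^3\int_{5B}\big(I_1|w|^2+|\nabla w|^2\big).$$
Sum over these cubes, integrate over $Z$, and use (8) and (c). ∎

## 4. The four-body problem

Translation-invariant states are not normalizable. We regard them as antisymmetric functions that are square integrable against an inverse polynomial weight. The formulas for $Q_\sigma$ and $R_\sigma$ still make sense.

A *homogeneous pair* $(\omega,\gamma)$ consists of a translation-invariant $(2,2)$-particle function $\omega$ and a $(1,1)$-particle function $\gamma$. The latter stands for the charge $c(x)=c_0T_x\gamma$. Let $\mathcal A_0(\omega,\gamma)$ be the value of $\mathcal A(\omega,c)$ at $x=0$. Then $\|\mathcal A_0\|^2$ is the energy per unit volume.

Two dimers at rest are described by $(\omega_0,\boldsymbol\phi)$, where $\boldsymbol\phi(x,y)=\phi(x-y)$ and $\omega_0=\frac12\boldsymbol\phi\boldsymbol\phi$. Since $a_\sigma(x)\omega_0=\sigma a^*_{-\sigma}(\phi_x)\boldsymbol\phi$, we have $Q_\sigma=0$ and
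$$\|\mathcal A_0(\omega_0,\boldsymbol\phi)\|^2=c_0^2\int_0^\infty\|p_t*\phi\|^2dt=\frac{c_0^4}8\int\frac{dk}{(2\pi)^3(k^2+1)^3}=4\pi.$$
This is the BCS value. We define
$$g=\inf\|\mathcal A_0(\omega_0+\chi,\boldsymbol\phi+\eta)\|^2,\tag{9}$$
over homogeneous pairs $(\chi,\eta)$ for which $a_+(0)\chi$ and $\eta$ are in $L^2$ with compact support.

This is the usual variational definition of a scattering length. For two elementary bosons with kinetic energy $-\frac12\Delta$ and interaction $V$, the same quantity is $\inf\frac12\int(|\nabla f|^2+V|f|^2)$ over $f$ with $f-1$ compactly supported. That equals $2\pi$ times their scattering length.

We need a Leibniz rule. A symmetric function $\theta$ of four points acts by multiplication on $\omega$. It also acts on $c(x)$, $Q_\sigma(t,x)$ and $R_\sigma(t,x)$, with the missing points set equal to $x$.

**Lemma 7.** Let $\theta$ be smooth and bounded, with $|\nabla\theta|+|\nabla^2\theta|\le\varpi$. Suppose that $\varpi$ is symmetric and $\varpi(Z)\le C(1+|Z-Z'|)^2\varpi(Z')$. Then
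$$\|\mathcal A(\theta\omega,\theta c)-\theta\mathcal A(\omega,c)\|\le C\big(\|\varpi\,a_+(\cdot)\omega\|+\|\varpi c\|\big).$$
If all the data are translation invariant, the same holds with the fields evaluated at $x=0$.

*Proof.* The first term of $Q_\sigma$ contributes
$$2\int hp_t(z)\,[\theta(x+z,Z)-\theta(x,Z)]\,\omega(x+z,Z)\,dz.$$
The bracket equals $z\cdot\nabla_1\theta(x+z,Z)+O\big(|z|^2(1+|z|)^2\varpi(x+z,Z)\big)$.

The linear part is controlled by Plancherel's theorem, since $\int|\nabla_k\widehat{hp_t}(k)|^2dt$ is bounded in $k$. The remainder is controlled by Young's inequality, since $\||z|^2(1+|z|)^2hp_t\|_1\le Ce^{-t/2}$. In the invariant case, fix one point of $Z$ instead of $x$ and argue in the same way.

The terms containing $c$ are bounded by $C\||z|(1+|z|)^2p_t\|_2\,\|\varpi c\|$, which is square integrable in $t$. ∎

**Lemma 8.** We have $g<4\pi$. Moreover, let $(\chi,\eta)$ be a homogeneous pair such that $a_+(0)\chi$ and $\eta$ lie in $L^2((1+|Z|)^{-2}dZ)$. Then for all $\lambda\in\mathbb C$,
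$$\|\mathcal A_0(\lambda\omega_0+\chi,\lambda\boldsymbol\phi+\eta)\|^2\ge g|\lambda|^2 .$$

*Proof.* Let $s$ be the distance of a four-point configuration from the total diagonal. Let $\theta_r\ge0$ be a smooth compactly supported function of $s/r$ that equals $1$ near $0$.

Lemma 7 with $\varpi=C(1+s)^{-2}$ shows that $\mathcal A_0(\theta_1\omega_0,\theta_1\boldsymbol\phi)\in L^2$. Its inner product with $\mathcal A_0(\omega_0,\boldsymbol\phi)$ involves only the components $R_\sigma$, and is strictly positive. Subtracting a small multiple of this pair lowers the energy, so $g<4\pi$.

For the second claim, we may assume $\mathcal A_0(\chi,\eta)\in L^2$. Lemma 7 with $\varpi=C/(r+s)$ and dominated convergence give $\mathcal A_0(\theta_r\chi,\theta_r\eta)\to\mathcal A_0(\chi,\eta)$ as $r\to\infty$. Now apply (9). ∎

## 5. The upper bound

**Proposition 9.** Let $v\in C_c^\infty(\Omega)$ be real and normalized. Let $L\to\infty$ and $N/L\to\alpha\in(0,\infty)$. There are normalized states in $\mathcal F_{N,N}$, supported in $L\Omega$, with $\|\rho_\sigma/N-v_L^2\|_1\to0$ and
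$$\mathcal E\le\frac N{L^2}\Big(\tfrac12\|\nabla v\|^2+g\alpha\int v^4+o(1)\Big).$$

*Proof.* Fix a competitor $(\chi,\eta)$ in (9) with finite energy $g'$. By a diagonal argument, it suffices to prove the bound with $g'$ in place of $g$.

Take $D$ from (6) and put $D_k=D^k/k!$. Let $\theta=v_L(\bar z)^2$, where $\bar z$ is the mean of the four points. Put $X=\theta\chi$ and $c^X=c_0\theta\,T_x\eta$. The trial state and its charge are
$$\Psi=D_N+XD_{N-2},\qquad c=c^D(D_{N-1}+XD_{N-3})+c^XD_{N-2}.$$
Write $QD$, $QX$ and $RX$ for the fields $Q_\sigma,R_\sigma$ of $(D,c^D)$ and $(X,c^X)$. Put $a=a_\sigma(p_{t,x})$ and $S=c^D(x)\,aD$. The product rule gives
$$Q_\sigma=(QD)D_{N-1}+(QX)D_{N-2}+(QD)XD_{N-3},\tag{10}$$
$$R_\sigma=(S+RX)D_{N-2}+\big(c^D\,aX+c^X\,aD\big)D_{N-3}+SXD_{N-4}.\tag{11}$$

*Few-body terms.* Apply Lemma 7 with $\varpi=CL^{-4}(1+|\bar z|/L)^{-2}$, and then dominated convergence. In norm,
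$$\mathcal A(X,c^X)=v_L(x)^2\,T_x\mathcal A_0(\chi,\eta)+o(L^{-3/2}).$$
Since $v$ and $\vartheta$ are Lipschitz, also $S=v_L(x)^2\,c_0T_xa_\sigma(p_t)\boldsymbol\phi+O(L^{-5/2})$. Hence
$$\tfrac12\sum_\sigma\big(\|QX\|^2+\|S+RX\|^2\big)=L^{-3}\Big(g'\int v^4+o(1)\Big).\tag{12}$$
The squared norms of $X$, $c^X$ and $S$ are $O(L^{-3})$. Also $\|QD\|^2=O(L^{-2})$ and $\|aD\|\le Ce^{-t}L^{-3/2}$.

*Comparison with bosons.* Let $d^*$ be multiplication by $D$. Its Schmidt decomposition is $d^*=\sum\mu_ia_+^*(f_i)a_-^*(f_i')$, with $\sum\mu_i^2=1$ and $\mu_i\le CL^{-3/2}$. Expanding $D^N$ gives
$$1\ge N!\,\|D_N\|^2\ge1-\binom N2\sum\mu_i^4=1-o(1).$$

Regard each doubly occupied level $i$ as one boson in mode $i$, and keep the singly occupied levels as a label. This defines an isometry $\iota$ with $\mathfrak b\iota=\iota d$, where $\mathfrak b=\sum\mu_i\mathfrak b_i$ satisfies $[\mathfrak b,\mathfrak b^*]=1$. Thus $d^{*k}=\iota^*\mathfrak b^{*k}\iota$. Normal ordering gives, for $Y$ with at most five particles,
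$$N!\,\|YD_{N-m}\|^2\le N^m\big(\|Y\|^2+N\|dY\|^2+N^2\|d^2Y\|^2\big).\tag{13}$$
For $Y_1$ with one particle and $Y_3$ with three, it gives
$$N!\,\|Y_1D_{N-1}+Y_3D_{N-2}\|^2\le N\|Y_1\|^2+N^2\|Y_3\|^2+N^3\|dY_3\|^2+2N^2\|Y_1\|\|dY_3\|.\tag{14}$$

*Error terms.* Suppose that on the support of $Y$, whenever a pair is deleted, one deleted point lies within $r$ of a remaining point or of a fixed point. Since $\sup_x\int D(x,y)^2dy\le CL^{-3}$, the Cauchy–Schwarz inequality gives
$$\|dY\|^2\le C(r/L)^3\|Y\|^2 .$$
This applies with $r=O(1)$ to $X$, $(QD)X$ and $SX$. It also applies to $QX(t,x)$, with fixed point $x$ and $r=L^{1/3}$, once we remove the exponentially small tails of $p_t$ and $hp_t$. Hence $\|d\,QX\|^2=O(L^{-5})$.

By (13), the last term of (10) and the last two terms of (11) have squared norms $O(L^{-2})/N!$. For the middle term of (11), use $\|c^DaX+c^XaD\|^2=O(L^{-6})$.

For the remaining terms we use (6) and (12)–(14). The result is
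$$N!\,\mathcal E(\Psi)\le\frac N{2L^2}\|\nabla v\|^2+\frac{N^2}{L^3}\,g'\int v^4+o(L^{-1}).$$

Finally, (13) gives $N!\,\|XD_{N-2}\|^2\to0$, so $N!\,\|\Psi\|^2\to1$. It also gives $N!\,\|a_\sigma(x)D_N\|^2\le N\|a_\sigma(x)D\|^2$. Both sides have integral $N(1+o(1))$, so the densities converge as claimed. ∎

## 6. The lower bound

Consider a sequence of normalized $\Psi\in\mathcal F_{N,N}$ with
$$N\to\infty,\qquad\bar\rho:=N/L^3\to0,\qquad\mathcal E(\Psi)\le C\bar\rho N.$$
A tilde denotes division by $\sqrt{\bar\rho N}$. On fields, define
$$(\mathbf a_\sigma(f)\Xi)(x)=a_\sigma(f_x)\Xi(x),\qquad(U_z\Xi)(x)=\Xi(x+z).$$
The operators $\mathbf a_\sigma$ satisfy the canonical anticommutation relations. A bounded sequence of fields $\beta$ is an *asymptotic vacuum* if $\mathbf a_\sigma(f)\beta\to0$ and $U_z\beta-\beta\to0$ in norm, for all $\sigma$, $f$ and $z$.

**Proposition 10.** Let $s\in C_c(\mathbb R^3)$ be real. Let $\zeta_1,\zeta_2,\zeta_3$ be asymptotic vacua with values in $\mathcal F_{N-1,N-1}$. Then
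$$\frac{\mathcal E(\Psi)}{\bar\rho N}\ge g\Big(\frac2N\int s(x/L)\rho_+(x)\,dx-\int s^2\Big)+\sum_j\Big(\operatorname{Re}\langle\zeta_j,\partial_jb\tilde\Psi\rangle-\tfrac12\|\zeta_j\|^2\Big)-o(1).$$

The idea is to extract from $\Psi$ a competitor for the four-body problem. We may pass to subsequences freely.

### Step 1: local limits

A *test vector* $\varphi$ is a finite sum of products $a^*(f_1)\cdots a^*(f_k)|0\rangle$, where each $f_i$ is in $L^2$ with every polynomial weight. Put $(\varphi\cdot\beta)(x)=(T_x\varphi)\beta(x)$. For asymptotic vacua $\beta,\beta'$, normal ordering gives
$$\langle\varphi\cdot\beta,\varphi'\cdot\beta'\rangle=\langle\varphi,\varphi'\rangle\langle\beta,\beta'\rangle+o(1).\tag{15}$$
Hence every bounded sequence of fields $\Xi$ has, along a subsequence, a *local limit* $J_\beta\Xi\in\mathcal F$, defined by
$$\langle\varphi,J_\beta\Xi\rangle=\lim\langle\varphi\cdot\beta,\Xi\rangle .$$
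The same holds for fields that depend square integrably on another variable, such as $t$. Moving operators onto $\beta$ shows that
$$J_\beta\,\mathbf a_\sigma(f)=a_\sigma(f)J_\beta,\qquad J_\beta\,\mathbf a^*_\sigma(f)=a^*_\sigma(f)J_\beta,\qquad J_\beta U_z=T_zJ_\beta.\tag{16}$$

The sequence $\tilde{\mathcal A}=\mathcal A(\tilde\Psi,\tilde c)$ is bounded. By Lemma 6, so are $\nabla b\tilde\Psi$ and
$$r_0=\tilde u-b\tilde\Psi,\qquad r_\sigma=a_\sigma(\cdot)\tilde\Psi-\sigma\mathbf a^*_{-\sigma}(\phi)\tilde u .$$
The fields $(U_z-1)\tilde u$ and $a_\sigma(\cdot+z)b\tilde\Psi$ have norm $O(1+|z|)$. In particular, $\mathbf a_\sigma(f)\tilde u$ is bounded for every $f$ allowed in a test vector, although $\tilde u$ itself is not.

### Step 2: the background state

Fix large constants $K$ and $M$. Tile space by cubes $B$ of side $\ell=K\bar\rho^{-1/3}$, and let $\mathcal N_{3B}$ count the particles in $3B$. Put
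$$d_B=\ell^{-3/2}\int_Bb_x\,dx,\qquad\Theta_B=\mathbf 1(\mathcal N_{3B}\le M),\qquad\Lambda^2=\ell^{-3}\sum_B\|\Theta_Bd_B^2\tilde\Psi\|^2.$$
We have
$$d_B^*d_B\le\int_{2B}b_x^*b_x\,dx\le C\mathcal N_{3B},\qquad[d_B,d_B^*]\le C.\tag{17}$$
The last bound follows from the Schmidt decomposition of the pair function of $d_B$, whose norm is bounded.

Let $n_B=\|d_B\mathbf 1(\mathcal N_{3B}\le M+4)\Psi\|^2$. By (17) and the Cauchy–Schwarz inequality, $\|\Theta_Bd_B^2\Psi\|^2\ge n_B^2-Cn_B$.

We next compare $n_B$ with $\int_B\rho_+$. Lemma 6(c) and Poincaré's inequality give
$$\sum_B\Big|\int_B\rho_+-\|d_B\Psi\|^2\Big|\le C\big(\sqrt{N\mathcal E}+\ell^2\mathcal E\big)=o(N).$$
Take $r=C_1\ell M^{-1/3}$ with $C_1$ a large constant. By packing, at most $M/2$ particles in $3B$ fail to be $r$-crowded. So (17) and Lemma 6(d) give
$$\sum_B\big|\|d_B\Psi\|^2-n_B\big|\le C\sum_B\langle\mathcal N_{3B}\mathbf 1(\mathcal N_{3B}>M)\rangle\le Cr^3\mathcal E\le CK^3N/M.$$
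Let $s_B$ be the value of $s(\cdot/L)$ at the center of $B$. Using $n_B^2\ge2K^3s_Bn_B-K^6s_B^2$ and $\ell/L\to0$, we obtain
$$\Lambda^2\ge\frac2N\int s(x/L)\rho_+-\int s^2-C_s\big(K^{-3}+K^3/M\big)-o(1).\tag{18}$$

If $\Lambda=0$ along a subsequence, take $\beta=0$ and go to Step 5. Otherwise define
$$\beta(x)=\beta_B:=\Lambda^{-1}\ell^{-3}\Theta_Bd_B^2\tilde\Psi\qquad(x\in B).$$
Then $\|\beta\|=1$ and $\|U_z\beta-\beta\|^2\le C|z|/\ell$. For compactly supported $f$ and large $\ell$, we have $\|\mathbf a_\sigma(f)\beta\|^2\le M\|f\|_1^2/\ell^3$. So $\beta$ is an asymptotic vacuum with values in $\mathcal F_{N-2,N-2}$. Write $J=J_\beta$.

### Step 3: the limiting four-body state

The sequence $(1+|z|)^{-3}a_+(\cdot+z)b\tilde\Psi$ is bounded in $L^2(dz;\mathcal K)$. Its local limit defines $J(b\tilde\Psi)$, and hence $\gamma=J\tilde u$, as $(1,1)$-particle functions. We have $(1+|x|)^{-3}\gamma(x,y)\in L^2$.

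The rules (16) remain valid for $\tilde u$, on test vectors with at least one particle. Indeed, the errors have the form $\langle\varphi\cdot\beta',\tilde u\rangle$, where $\beta'\to0$ and $\varphi$ contains a creation operator. They vanish because $\mathbf a_\sigma(f)\tilde u$ is bounded. In particular,
$$a_-(\phi)\gamma\in L^2,\qquad\|T_z\gamma-\gamma\|\le C(1+|z|).\tag{19}$$

Put $w=a_-^*(\phi)\gamma+Jr_+$. For a $(2,2)$ test vector $\varphi=a_+^*(f)\varphi'$, dominated convergence in $z$ gives
$$\lim\int\langle(\varphi\cdot\beta)(x),\tilde\Psi\rangle\,dx=\int\overline{f(z)}\,\langle\varphi',T_zw\rangle\,dz.$$
The left side depends only on $\varphi$. Thus $a_+(z)\omega=T_zw$ defines an antisymmetric, translation-invariant function $\omega$. Testing $\tilde Q_\sigma$ and $\tilde R_\sigma$ against test vectors multiplied by $C_c^\infty$ functions of $t$ now gives
$$J\tilde{\mathcal A}=\mathcal A_0(\omega,\gamma).\tag{20}$$

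### Step 4: its behavior at infinity

Let $\equiv$ denote equality modulo $L^2$. The definition of $w$ says that
$$\omega(0,y',x,y)\equiv\phi(y')\gamma(x,y)-\phi(y)\gamma(x,y').$$
By antisymmetry and translation invariance, the left side equals $\omega(0,y-x,-x,y'-x)$. Therefore
$$\phi(y')\gamma(x,y)-\phi(y)\gamma(x,y')\equiv\phi(y-x)\gamma(-x,y'-x)-\phi(y'-x)\gamma(-x,y-x).$$
Integrate against $\phi(y')\,dy'$. The second term on the left is in $L^2$ by (19). The second term on the right is in $L^2$ because $\phi*\phi$ decays exponentially. Hence, for some function $\psi$,
$$\gamma(x,y)\equiv\psi(x)\phi(x-y),\qquad\|\psi(\cdot+z)-\psi\|_2\le C(1+|z|),\tag{21}$$
where the second bound uses (19).

To identify $\psi$ at infinity, put $\psi_N(z)=\int\langle\beta(x),b_{x+z}b_x\tilde\Psi\rangle dx$. These functions are locally uniformly bounded. They converge pointwise to $\psi_\infty(z)=\langle0|b_z(\gamma-Jr_0)\rangle$. Since $\langle0|b_z\boldsymbol\phi\rangle=1$ and $b_z$ is local, (21) gives $\psi_\infty\equiv\psi$.

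Let $V_B(x,y)=\Theta_Bb_xb_y\tilde\Psi$. It is symmetric in $x$ and $y$, and its mean over $B\times B$ is $\Lambda\beta_B$. By (17), the bound on $\nabla b\tilde\Psi$, and Poincaré's inequality,
$$\sum_B\int_{2B\times2B}\big(\|\nabla V_B\|^2+\ell^{-2}\|V_B-\Lambda\beta_B\|^2\big)\le C_M.$$
For $|z|<\ell/2$ we have $\psi_N(z)-\Lambda=\sum_B\int_B\langle\beta_B,V_B(x,x+z)-\Lambda\beta_B\rangle dx$. Hardy's inequality on a ball, followed by Cauchy–Schwarz, gives
$$\int_{|z|<\ell/2}\frac{|\psi_N-\Lambda|^2}{|z|^2}\le C\int_{|z|<\ell/2}\big(|\nabla\psi_N|^2+\ell^{-2}|\psi_N-\Lambda|^2\big)\le C_M.$$
So $\Lambda$ is bounded, and we may assume $\Lambda\to\lambda$. By Fatou's lemma, $(\psi_\infty-\lambda)/|z|\in L^2$.

Put $\eta=\gamma-\lambda\boldsymbol\phi$ and $\chi=\omega-\lambda\omega_0$. Then $(1+|x|)^{-1}\eta\in L^2$ and $a_+(0)\chi\equiv a_-^*(\phi)\eta$. Lemma 8 and (20) give
$$\|J\tilde{\mathcal A}\|^2\ge g\lim\Lambda^2.\tag{22}$$

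### Step 5: the kinetic energy

Since $2hp_t*\phi=c_0p_t$, we have exactly
$$\tilde Q_\sigma(t)=2\int hp_t(z)\big(\sigma\mathbf a^*_{-\sigma}(\phi_z)(U_z-1)\tilde u+U_zr_\sigma\big)dz.$$
Let $\zeta=\zeta_j$ and $\mathbf m=\lim\langle\zeta,\nabla b\tilde\Psi\rangle\in\mathbb C^3$. Write $\tilde u=b\tilde\Psi+r_0$ and move the translations onto $\zeta$. This gives $J_\zeta(U_z-1)\tilde u=(\mathbf m\cdot z)|0\rangle$.

Thus $J_\zeta\tilde Q_\sigma$ is a one-particle function. With $\xi=k^2+1$, its Fourier transform is
$$\big(2i\sigma c_0\,\mathbf m\cdot k\,(\xi^{-1}-t)+2\xi\,\widehat{J_\zeta r_\sigma}(k)\big)e^{-t\xi}.$$
Let $w_j$ be the vector with zero $R$-components whose $Q_\sigma$-components have Fourier transform
$$2^{-1/2}\cdot2i\sigma c_0k_j\Big(\frac1{2\xi}-t\Big)e^{-t\xi}.$$
We use three integrals:
$$\int_0^\infty\Big(\frac1{2\xi}-t\Big)e^{-2t\xi}dt=0,\qquad\int_0^\infty\Big(\frac1{2\xi}-t\Big)^2e^{-2t\xi}dt=\frac1{8\xi^3},\qquad\int\frac{k_ik_j}{\xi^3}\frac{dk}{(2\pi)^3}=\frac{\delta_{ij}}{32\pi}.$$
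The first removes the unknown term $J_\zeta r_\sigma$. The other two give
$$\langle w_i,w_j\rangle=\tfrac12\delta_{ij},\qquad\langle w_j,J_{\zeta_j}\tilde{\mathcal A}\rangle=\tfrac12\lim\langle\zeta_j,\partial_jb\tilde\Psi\rangle.$$

### Step 6: adding the two energies

The $Q$-components of $w_0=J_\beta\tilde{\mathcal A}$ have three particles, so $w_0$ is orthogonal to each $w_j$. Apply $\|\tilde{\mathcal A}\|^2\ge2\operatorname{Re}\langle Y,\tilde{\mathcal A}\rangle-\|Y\|^2$ with $Y=w_0\cdot\beta+\sum_jw_j\cdot\zeta_j$, after approximating the $w$'s by test vectors. By (15),
$$\|\tilde{\mathcal A}\|^2\ge\|w_0\|^2+\sum_j\big(\operatorname{Re}\langle\zeta_j,\partial_jb\tilde\Psi\rangle-\tfrac12\|\zeta_j\|^2\big)-o(1).$$
Insert (22) and (18). Then let $M\to\infty$, followed by $K\to\infty$. This proves Proposition 10. ∎

## 7. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Rescale by $L=1/\mathfrak a$, so that $\bar\rho L^2=N/L\to\alpha$. Proposition 9 gives the upper bound. Approximate minimizers therefore satisfy $\mathcal E\le C\bar\rho N$.

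Put $V(y)=L^{3/2}N^{-1/2}b_{Ly}\Psi$. Let $\Gamma_N\ge0$ be the operator on $L^2(\mathbb R^3)$ with kernel $\langle V(y'),V(y)\rangle$. By Lemma 6(c), $\operatorname{Tr}\Gamma_N\to1$ and $\operatorname{Tr}(-\Delta\Gamma_N)\le C$. Also, $V$ vanishes at distance more than $1/L$ from $\Omega$.

By Rellich's theorem, a subsequence of $\Gamma_N$ converges in trace norm to some $\Gamma$. The eigenfunctions of $\Gamma$ with nonzero eigenvalue are $H^1$ functions supported in $\overline\Omega$. They lie in $H_0^1(\Omega)$ because $\Omega$ is Lipschitz. By Lemma 6(c), the rescaled densities $\rho_\sigma/N$ converge in $L^1$ to the density $\varrho$ of $\Gamma$.

Let $\Pi$ project fields onto momenta $|k|\le k_0/L$ in the variable $x$, and take $\zeta_j=\Pi\,\partial_jb\tilde\Psi$. Clearly $U_z\zeta_j-\zeta_j\to0$. The convolution kernel of $\Pi$ has squared $L^2$ norm $Ck_0^3L^{-3}$. Since $\zeta_j=\Pi\zeta_j$, the Cauchy–Schwarz inequality gives
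$$\|\mathbf a_\sigma(f)\zeta_j\|^2\le Ck_0^3L^{-3}\iint\|a_\sigma(f_x)\zeta_j(x')\|^2dx\,dx'\le Ck_0^3\,\bar\rho\,\|f\|_1^2\|\zeta_j\|^2\to0 .$$
So the $\zeta_j$ are asymptotic vacua. Proposition 10 yields
$$\liminf\frac{L^2\mathcal E}N\ge\tfrac12\operatorname{Tr}\big(-\Delta\,\mathbf 1(-\Delta\le k_0^2)\,\Gamma\big)+g\alpha\int(2s\varrho-s^2).$$
Let $k_0\to\infty$, optimize over $s$, and add the external potential. The limiting energy is at least
$$\operatorname{Tr}\big((-\tfrac12\Delta+2W)\Gamma\big)+g\alpha\int\varrho^2\ \ge\ \operatorname{Tr}(h_*\Gamma)-g\alpha\int v_*^4\ \ge\ e_{GP}.$$
Here $h_*=-\frac12\Delta_\Omega+2W+2g\alpha v_*^2$. The nonnegative function $v_*$ is an eigenfunction of $h_*$, so it is the nondegenerate ground state. This proves the energy limit, and equality forces $\Gamma=|v_*\rangle\langle v_*|$.

Let $\Phi'(x,y)=L^{-3/2}v_*(x/L)\phi(x-y)$. Since $a_-(\phi_x)a_+(x)\Psi\approx b_x\Psi$,
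$$N^{-1}\langle\Phi',\gamma^{(2)}\Phi'\rangle=\langle v_*,\Gamma_Nv_*\rangle+o(1)\to1.$$
The rescaled $\Phi$ differs from $\Phi'$ by $o(1)$ in $L^2$, and $\gamma^{(2)}\le N$. This proves the last claim. ∎

### Proof of Theorem 3

Set $\mathfrak a=1$ and fix $\alpha>0$. Divide the cube into $m^3$ equal cubes, with $m=\lfloor(N/\alpha L)^{1/2}\rfloor$, and distribute the pairs as evenly as possible. Each small cube has side $L'\to\infty$ and holds $N'$ pairs, with $N'/L'\to\alpha$. Proposition 9 and Lemma 5 give
$$E+2N\le\bar\rho N\Big(\frac{\|\nabla v\|^2}{2\alpha}+g\int v^4+o(1)\Big)$$
for every real normalized $v\in C_c^\infty((0,1)^3)$. Let $\alpha\to\infty$, and then let $v\to1$ in $L^4$. This gives $E+2N\le(g+o(1))\bar\rho N$.

The matching lower bound is Proposition 10 with $\zeta_j=0$ and with $s$ decreasing to the indicator of the closed unit cube.

It remains to bound $g$. Take $r=C\bar\rho^{-1/3}$ with $C$ large. By packing, at least half of the particles in the cube are $r$-crowded in every configuration. Lemma 6(d) gives $\mathcal E\ge\bar\rho N/C'$, so $g>0$. Lemma 8 gives $g<4\pi$. Hence $0<\mathfrak a_{dd}<2\mathfrak a$. ∎
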